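\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Ergodicity of conservative endomorphisms of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\hm}{\hat m}
\newcommand{\hM}{\hat M}
\newcommand{\tx}{\tilde x}
\newcommand{\tX}{\tilde X}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\area}{\operatorname{area}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{\textbf{Remark}}

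\begin{document}

\begin{abstract}
We prove that a non-invertible, area-preserving $C^2$ map of the 2-torus is
ergodic, and even mixing, whenever its linear part has no eigenvalue $\pm1$.
No hyperbolicity is assumed of the map.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $m$ be Lebesgue measure on $\T^2=\R^2/\Z^2$. A $C^1$ map $f:\T^2\to\T^2$
is \emph{conservative} if $m(f^{-1}E)=m(E)$ for all Borel sets $E$. Such a map
has Jacobian at least one everywhere, so it is a covering. Its \emph{linear
part} is the integer matrix $A$ that it induces on $\pi_1(\T^2)$. This matrix
determines the homotopy class of $f$, and each point has $|\det A|$ preimages.

The homotopy class of a conservative surface diffeomorphism never forces
ergodicity, since the map can be deformed to have an invariant disc. On the
circle, by contrast, every conservative $C^2$ map of degree at least two is
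expanding and therefore ergodic. Non-invertible conservative maps of $\T^2$
lie between these cases. They expand area, but they may contract some
directions and need not have a dominated splitting.

M.~Andersson \cite{And} discovered that topology alone still restricts these
maps: if $|\det A|\ge2$ and $\pm1$ is not an eigenvalue of $A$, then every
conservative map with linear part $A$ is transitive. His theorem leaves the
measurable version open.

\begin{question}\label{q:main}
Is every conservative $C^2$ map in these homotopy classes ergodic?
\end{question}

The positive results known to us all assume some form of hyperbolicity.
Expanding maps and Anosov endomorphisms are classical; see \cite{QXZ}.
Andersson, Carrasco and Saghin \cite{ACS} found open sets of non-uniformly
hyperbolic, stably ergodic maps without dominated splitting. Hammerlindl and
Tyler \cite{HT} showed that essential accessibility implies ergodicity for
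center bunched partially hyperbolic endomorphisms with constant Jacobian. In
the invertible setting, the closest analogues also need partial hyperbolicity:
the ergodicity of conservative derived-from-Anosov systems on $\T^3$
\cite{HU,GS}, and the passage from transitivity to ergodicity in dimension
three \cite{Feng}. We answer Question \ref{q:main} with no further hypothesis.

\begin{thm}\label{thm:main}
Let $f:\T^2\to\T^2$ be a conservative $C^2$ map with linear part $A$. If
$|\det A|\ge2$ and neither $1$ nor $-1$ is an eigenvalue of $A$, then the
natural extension of $(f,m)$ is a Kolmogorov automorphism. In particular, $f$
is ergodic and mixing.
\end{thm}

All other homotopy classes of coverings contain smooth conservative maps that
are not transitive \cite{And}. This gives the following characterization.

\begin{cor}\label{cor:classes}
For an integer matrix $A$ with $\det A\ne0$, the following are equivalent:
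\begin{enumerate}
\item every conservative $C^2$ map with linear part $A$ is ergodic;
\item every conservative $C^2$ map with linear part $A$ is mixing;
\item $|\det A|\ge2$, and $A$ has no eigenvalue $\pm1$.
\end{enumerate}
\end{cor}

The theorem is false for $C^1$ maps. Quas \cite{Quas} constructed a
non-ergodic $C^1$ expanding circle map preserving Lebesgue measure, and its
product with itself is a counterexample.

\smallskip

Our strategy comes from the work of Hammerlindl and Shi \cite{HS} on
derived-from-Anosov diffeomorphisms of $\T^3$, which builds on \cite{HU,GS}.
They apply the Franks semiconjugacy, which need not be injective, to the
leaves of an invariant lamination. The images cannot cross and are permuted by
a dense group of translations, so they are parallel lines. Diophantine
properties of the linear model then constrain the center Lyapunov exponent.

We apply this idea to the Pesin unstable curves of two disjoint invariant
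sets. Three new steps are needed. First, it is not clear that such curves
avoid each other, because the second Lyapunov exponent may vanish and the
unstable direction depends on the past. Proposition \ref{prop:density} shows
that \emph{every} point of a typical unstable curve is a density point of the
corresponding set. Its proof is related to the julienne arguments of
\cite{GPS,BW}. Second, the images of the curves need not be graphs and might
fill open sets, so Proposition \ref{prop:paths} replaces
\cite[Proposition 2.1]{HS}. Third, there is no center bundle on which to
compare periodic exponents. We combine Diophantine approximation with the
growth of area instead, in Proposition \ref{prop:thin}. Growth of area is also
the mechanism behind \cite{And}.

\vskip2mm
\noindent{\bf Organization of the paper:} Section \ref{sec:cover} contains the
topological arguments, all on $\R^2$. Section \ref{sec:density} recalls the
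Pesin theory that we use and proves the statement on density points. Section
\ref{sec:pinsker} combines them to prove Theorem \ref{thm:main}.

\section{Paths on the universal cover}\label{sec:cover}

We begin with a fact about the plane that involves no dynamics. Two paths
\emph{cross stably} if any two paths that are sufficiently close to them, in
the uniform metric, intersect.

\begin{prop}\label{prop:paths}
Let $\cA$ and $\cB$ be families of continuous paths in $\R^2$, each closed
under restriction and reversal. Suppose that every non-zero linear functional
is non-constant on some path of $\cA$ and on some path of $\cB$. Then there
are $\alpha\in\cA$, $\beta\in\cB$ and $v\in\R^2$ such that $\alpha$ and
$\beta+v$ cross stably.
\end{prop}

\begin{proof}
Assume the conclusion fails. For a functional $\ell\ne0$, say that
$\alpha:[s_0,s_1]\to\R^2$ \emph{rises by} $u>0$ if
$\ell(\alpha(s)-\alpha(s_0))$ equals $u$ at $s_1$ and lies in $(0,u)$ for
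$s_0<s<s_1$. A path on which $\ell$ oscillates by at least $u$ has a subpath,
possibly reversed, that rises by $u$. For a functional $\psi$, put
$M_\psi(\alpha)=\max_s\psi(\alpha(s)-\alpha(s_0))$.

\begin{claim}\label{claim:compare}
If $\alpha\in\cA$ and $\beta\in\cB$ rise by the same amount and $\psi$ is
independent of $\ell$, then $M_\psi(\alpha)=M_\psi(\beta)$.
\end{claim}

\begin{proof}[Proof of the claim]
By symmetry, suppose that $M_\psi(\alpha)<M_\psi(\beta)$. Use $(\psi,\ell)$ as
coordinates. Translate the paths so that $\alpha(s_0)=(0,0)$ and $\beta$
starts at $\beta(t_0)=(-\ep,0)$, where
$0<\ep<M_\psi(\beta)-M_\psi(\alpha)$. Let $t_*$ maximize $\psi\circ\beta$.
Consider $\alpha(s)-\beta(t)$ on the boundary of $[s_0,s_1]\times[t_0,t_*]$.
At the corner $(s_0,t_0)$ it equals $(\ep,0)$. On the side $t=t_*$ its first
coordinate is negative. At all other boundary points its second coordinate is
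positive on the sides $t=t_0$ and $s=s_1$, and negative on the side $s=s_0$.
This loop therefore avoids the origin and winds once around it. The same is
true after a small perturbation, so the two paths cross stably.
\end{proof}

Let $\alpha\in\cA$ rise by $w$, where $w$ is less than the oscillation of
$\ell$ on some path of $\cB$. We show that $\alpha$ lies in a line. If it does
not, there is a non-empty open set of functionals whose maximum on $\alpha$ is
attained at neither endpoint. Choose $\psi_1,\psi_2$ in this set so that
$\psi_1,\psi_2,\ell$ are pairwise independent. Measure heights by $\ell$, from
the start of $\alpha$. For $u<w$, let $\alpha'$ be the part of $\alpha$ up to
its first visit to height $u$, and $\alpha''$ the part after its last visit to
height $w-u$. Both rise by $u$. If $u$ is close to $w$, both contain a maximum
point of each $\psi_i\circ\alpha$. Comparing them with one path of $\cB$ gives
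$M_{\psi_i}(\alpha')=M_{\psi_i}(\alpha'')$ for $i=1,2$. Hence they start at
the same point. This is impossible, since their initial heights differ.

Thus $\cA$ contains a non-constant path in a line. Repeating the argument with
a functional that vanishes on its direction gives another such path in a
different direction. By symmetry $\cB$ contains a non-constant path in a line
as well. We obtain straight paths $\alpha\in\cA$ and $\beta\in\cB$ in
independent directions. Choose $\ell$ non-constant on both, and restrict them
so that they rise by the same amount. If $\psi$ is constant on $\beta$ and
positive on the displacement of $\alpha$, then
$M_\psi(\alpha)>0=M_\psi(\beta)$. This contradicts the claim.
\end{proof}

From now on, $f$ is as in Theorem \ref{thm:main}. Write $J=|\det Df|$.
Invariance of $m$ means that $\sum_{y\in f^{-1}(x)}1/J(y)=1$. The sum has at
least two terms, so there is $\kappa>0$ with $J\ge e^\kappa$ everywhere. Fix a
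lift $F:\R^2\to\R^2$. It is a diffeomorphism, $F(x+k)=F(x)+Ak$ for
$k\in\Z^2$, and $F-A$ is bounded.

No eigenvalue of $A$ has modulus one. The conclusion of the theorem is
unchanged by passing to an iterate. We may therefore assume that the real
eigenvalues of $A$ are positive, and that a line invariant under some power of
$A$ is invariant under $A$. Either $A$ is \emph{expanding}, or it is a
\emph{saddle} with eigenvalues $0<\mu_s<1<\mu_u$. The eigenlines of a saddle
are irrational.

Call a subspace $V\subset\R^2$ \emph{admissible} in each of these cases: $A$
is expanding and $V$ is an invariant line; $A$ has non-real eigenvalues and
$V=0$; $A$ is a saddle and $V$ is its stable line. For a suitable norm, $A$
induces a similarity $\bar A$ of $\R^2/V$ with ratio $\mu>1$. Write $\bar x$
for the class of $x$. As in \cite{Franks}, the maps
$\bar A^{-n}\overline{F^n}$ converge uniformly to a continuous map
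$H_V:\R^2\to\R^2/V$ such that
\[
H_V\circ F=\bar A\circ H_V,\qquad H_V(x+k)=H_V(x)+\bar k,\qquad
\sup_x|H_V(x)-\bar x|<\infty .
\]
If $A$ is expanding, then $A^{-n}F^n$ converges uniformly to the Franks
semiconjugacy $h:\R^2\to\R^2$, and $H_V=\bar h$.

If $A$ is a saddle, choose non-zero functionals with $\ell_uA=\mu_u\ell_u$ and
$\ell_sA=\mu_s\ell_s$. Put
\[
H^u=\lim_{n\to\infty}\mu_u^{-n}\ell_u\circ F^n,\qquad
H^s=\lim_{n\to\infty}\mu_s^{n}\ell_s\circ F^{-n}.
\]
The first is $H_V$ for the stable line. The second is continuous and satisfies
$H^s\circ F=\mu_sH^s$ and $|H^s-\ell_s|\le K$ for a constant $K$. In general
it does not commute with integer translations, so we define
\[
Z=\{x: H^s(F^nx+k)=H^s(F^nx)+\ell_s(k)\text{ for all }n\ge0,\ k\in\Z^2\}.
\]

\begin{prop}\label{prop:thin}
Let $H=H_V$ for an admissible $V$ and $D=[-1,2]^2$. Alternatively, let $A$ be
a saddle, $H=H^s$ and $D=[-1,2]^2\cap Z$. There are $\gamma>0$ and a sequence
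$r_i\to0$ of positive numbers such that
\[
m\{x\in D:|H(x)-t|\le r_i\}\le r_i^{\gamma}\qquad\text{for all }t\text{ and }i.
\]
\end{prop}

\begin{proof}
Let $E=\{x\in D:|H(x)-t|\le r\}$. When $H=H^s$, let $V$ be the unstable line
and $\mu=\mu_s$. We always have $m(E)\le e^{-\kappa j}m(F^jE)$.

If $V=0$, take the largest $j$ with $\mu^jr\le1$. Then $F^jE$ lies in a ball
of fixed radius, and the estimate follows for all small $r$.

Suppose $V$ has irrational slope $\theta$. Normalize so that
$\bar k=k_2-\theta k_1$. If $q$ is the denominator of a convergent of
$\theta$, then $|\bar k|\ge1/(2q)$ for all $k\in\Z^2$ with $0<|k|_\infty<q$.
Let $L>1$ be a Lipschitz constant of $F$ for the maximum norm. Take the
largest $j$ with $3L^j<q$, and put
\[
r=\bigl(5q\max(1,\mu)^j\bigr)^{-1}.
\]
If $x$ and $x+k$ both lie in $F^jE$, then $|k|_\infty<q$ and
$|\bar k|=|H(x+k)-H(x)|\le2\mu^jr<1/(2q)$. Hence $k=0$. So $F^jE$ projects
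injectively to $\T^2$, and $m(E)\le e^{-\kappa j}$. As $\log(1/r)$ is at most
a constant times $j$, letting $q\to\infty$ gives the sequence $r_i$.

Finally, suppose $V$ is a rational line. Then $\mu\ge2$ is an integer, and $H$
descends to a semiconjugacy from $f$ to multiplication by $\mu$ on $\R/\Z$.
Let $I\subset\R/\Z$ be an arc of length less than $1/\mu$. The preimages
$F^{-1}(x+k)$ of a point realize all $\mu$ possible values of $H$, so at least
one of them lies outside $H^{-1}(I)$. Therefore
\[
m(H^{-1}I)\le(1-1/\max J)\,m(H^{-1}(\mu I)).
\]
Iterating this inequality gives the estimate for all small $r$.
\end{proof}

For the rest of the section $A$ is a saddle. Call a subset of $\R^2$
\emph{horizontal} if it is path connected, $\ell_s$ oscillates on it by at
most $2K$, and $\ell_u$ is unbounded on it both above and below. A path whose
endpoints lie strictly above and strictly below a horizontal set, as measured
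by $\ell_s$, must meet it. Since $\ell_s(\Z^2)$ is dense, we have the
following.

\begin{lemma}\label{lem:meet}
If $H^s$ is not constant along a path $\alpha$, then for all large $j$ the
path $F^{-j}\alpha$ meets an integer translate of every horizontal set.
\end{lemma}

\begin{proof}
For large $j$, the oscillation of $\ell_s$ on $F^{-j}\alpha$ exceeds $2K$.
\end{proof}

\begin{prop}\label{prop:equivariant}
Let $W$ be a horizontal set such that $H^s$ is constant on $W+k$ for every
$k\in\Z^2$. Then $H^s(x+k)=H^s(x)+\ell_s(k)$ for all $x\in W$ and $k\in\Z^2$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the closure of $W$, and let $c(k)$ be the value of $H^s$ on
$\Lambda+k$. If $\Lambda$ meets $\Lambda+k$, then $c(jk)=c(0)$ for all $j$.
Since $c(jk)-j\ell_s(k)$ is bounded, this forces $k=0$. So the translates of
$\Lambda$ are disjoint.

Let $U^+$ and $U^-$ be the components of $\R^2\setminus\Lambda$ that contain
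the half-planes $\ell_s\gg0$ and $\ell_s\ll0$. They are distinct. Suppose that
$\ell_s(k)>0$. If the connected set $\Lambda+k$ were not contained in $U^+$,
it would be disjoint from $U^+$, and so $U^+\subset U^++k$. Iterating this
inclusion is impossible, because $\ell_s$ is bounded below on $U^+$. Hence
$\Lambda+k\subset U^+$.

On the other hand, suppose $H^s(y)<c(0)$. Take a ray from $F^{-n}y$ along
which $\ell_s$ decreases. On this ray $H^s\le\mu_s^{-n}H^s(y)+2K$, which is
less than $\mu_s^{-n}c(0)$ for large $n$. The image of the ray under $F^n$
avoids $\Lambda$ and joins $y$ to the lower half-plane. So $y\in U^-$. It
follows that $c(k)\ge c(0)$. Applying this to translates of $\Lambda$ shows
that $c(k)$ is a non-decreasing function of $\ell_s(k)$.

For $k'=A^nk''$ with $k''\in\Z^2$, we have
$H^s(x+k')=\mu_s^nH^s(F^{-n}x+k'')$. Consequently
\[
|c(k')-c(0)-\ell_s(k')|\le2K\mu_s^n\qquad\text{for }k'\in A^n\Z^2 .
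\]
(This estimate is familiar for Anosov endomorphisms; see \cite{AGGS}.) The set
$\ell_s(A^n\Z^2)$ is dense in $\R$. Approximate $\ell_s(k)$ by its elements
from above and from below, use monotonicity, and let $n\to\infty$. This gives
$c(k)=c(0)+\ell_s(k)$.
\end{proof}

\section{Unstable manifolds and density points}\label{sec:density}

Let $\hM$ be the space of orbits $\hx=(x_j)_{j\in\Z}$ of $f$, with the shift
$\sigma$ and the projection $\pi(\hx)=x_0$. Let $\hm$ be the invariant measure
that projects to $m$. The Lyapunov exponents $\lam_1\ge\lam_2$ are invariant
functions of $x_0$, and $\lam_1+\lam_2\ge\kappa$. On
\[
M'=\{\lam_2\le0\}
\]
we have $\lam_1\ge\kappa$. There the Oseledets line $E^u(\hx)$ of $\lam_1$
depends on the whole orbit, while the line $E^c(x_0)$ of $\lam_2$ depends only
on $x_0$.

We use the following results on $C^2$ endomorphisms. Items (1) and (2) are the
invariant manifold theorems \cite[Chapter V]{QXZ}. Item (3) combines the
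entropy formula for absolutely continuous measures \cite{Liu} with the
description of the measures that satisfy it \cite{QZ}. See also
\cite[Chapters VI and VII]{QXZ}.

\begin{thm}\label{thm:pesin}
There is a measurable partition $\xi$ of $\hM$ such that the following hold
for almost every $\hx$.
\begin{enumerate}
\item The \emph{leaf}
$\{\hy:\limsup_{j\to\infty}\frac1j\log d(x_{-j},y_{-j})<0\}$ is a copy of $\R$
or $\R^2$, immersed in $\T^2$ by $\pi$ with class $C^1$. The diameters of its
compact subsets tend to zero under $\sigma^{-j}$, in the leaf metric. If
$\lam_2>0$, it has dimension two. If $\lam_2\le0$, it is a curve tangent to
$E^u(\hx)$, and the upper limit is at most $-\lam_1$ at each of its points.
\item If $\lam_2<0$, there is a $C^1$ \emph{stable arc} through $x_0$, tangent
to $E^c(x_0)$. For every $\ep>0$ there is a constant $c$ such that
$d(f^jy,x_j)\le c\,e^{(\lam_2+\ep)j}d(y,x_0)$ for $j\ge0$ and all $y$ on the
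arc near $x_0$.
\item The atom $\xi(\hx)$ lies in the leaf and contains an open neighborhood
$U(\hx)$ of $\hx$ in the leaf. On $U(\hx)$, the conditional measure of $\hm$
has a positive continuous density with respect to the volume of the leaf.
\end{enumerate}
\end{thm}

We write $W^u(\hx)\subset\R^2$ for the lift of the immersed leaf through a
chosen lift $\tx_0$ of $x_0$. Item (1) has the following consequence, which we
call \emph{exhaustion}. Choose a neighborhood $U'(\hx)$ of $\hx$ in its leaf,
measurably, for $\hx$ in an invariant set. Then
$\sigma^jU'(\sigma^{-j}\hx)$ contains a prescribed compact part of the leaf of
$\hx$ with conditional probability tending to one. By recurrence, these sets
cover almost every leaf.

Let $\Pi$ be the Pinsker algebra of $(\sigma,\hm)$. It contains all invariant
sets, and Theorem \ref{thm:main} asserts that it is trivial.

\begin{lemma}\label{lem:pinsker}
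Up to a null set, each element of $\Pi$ is a union of atoms of $\xi$ and has
the form $\pi^{-1}(X)$.
\end{lemma}

\begin{proof}
Partition $\hM$ according to the dyadic square of side $2^{-k}$ that contains
$x_0$. The Pinsker algebras of the resulting processes increase to $\Pi$, and
each of them is both the future tail and the past tail of its process
\cite{Rokhlin}. Future tail events depend only on $x_0$. By the Borel--Cantelli
lemma, almost surely $x_{-j}$ is at distance at least $j^{-2}$ from the
boundaries of the squares for all large $j$. All points of the leaf of $\hx$
then have the same remote past as $\hx$. So past tail events are unions of
atoms of $\xi$, up to null sets.
\end{proof}

Call $X\subset\T^2$ a \emph{Pinsker set} if $\pi^{-1}X\in\Pi$. For $n\in\Z$,
define the Pinsker set $X_n$ by $\pi^{-1}X_n=\sigma^n\pi^{-1}X$. Let $\tX_n$
be its preimage in $\R^2$, and $X_n^*$ the set of Lebesgue density points of
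$\tX_n$. We omit the index when $n=0$. Since $f^{-1}X_{n+1}=X_n$ up to a null
set, we have the exact identities
\[
F(X_n^*)=X_{n+1}^*,\qquad X_n^*+\Z^2=X_n^* .
\]
If $X$ and $Y$ are disjoint, then so are $X_n^*$ and $Y_n^*$.

We next introduce charts over $M'$. Let $0<\ep<\kappa/100$. Pesin's reduction
theorem \cite[Theorem S.2.10]{KM} gives a measurable family of linear maps
$C(\hx)$ that send the two coordinate axes to $E^u(\hx)$ and $E^c(x_0)$. With
$C_j=C(\sigma^j\hx)$, the norms $\|C_j^{\pm1}\|$ are $O(e^{\ep|j|})$, and
\[
C_{j+1}^{-1}Df(x_j)C_j=\operatorname{diag}(\pm a_j,\pm b_j),\qquad
|\log a_j-\lam_1|\le\ep,\quad|\log b_j-\lam_2|\le\ep .
\]
Choose lifts $\tx_j$ of $x_j$. In the coordinates $p\mapsto\tx_j+C_jp$, the
map $f$ is represented by the diffeomorphisms
\[
G_j(p)=C_{j+1}^{-1}\bigl(F(\t x_j+C_jp)-F(\t x_j)\bigr),
\]
where $\t x_j$ denotes $\tx_j$. They fix the origin, and $DG_j$ has Lipschitz
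constant $L_j=O(e^{3\ep|j|})$. In charts we use the maximum norm, and $Q(p,r)$
is the closed square of radius $r$ about $p$. Write
$a_{i,j}=a_i\cdots a_{j-1}$ and $b_{i,j}=b_i\cdots b_{j-1}$.

\begin{lemma}\label{lem:cones}
There are constants $e_*,c_*>0$ and $\theta<1$, depending only on $f$, with
the following property. For $i\le j<n$, let $B_j$ be a square and put
$e_j=L_j\sup_{p\in B_j}|p|$. Assume $\sum e_j\le e_*$. Call an orbit
$q_{j+1}=G_j(q_j)$ \emph{confined} if $q_j\in B_j$ for $i\le j<n$. Let
$\Delta_j=(\Delta_j^1,\Delta_j^2)$ be the difference of two confined orbits.
\begin{enumerate}
\item If $|\Delta_i^2|\le|\Delta_i^1|$, the same holds at all later times, and
$\frac12a_{i,j}|\Delta_i|\le|\Delta_j|\le2a_{i,j}|\Delta_i|$.
\item If $|\Delta_n^1|\le|\Delta_n^2|$, the same holds at all earlier times,
and $\frac12b_{j,n}|\Delta_j|\le|\Delta_n|\le2b_{j,n}|\Delta_j|$. If
$\Delta_n^1=0$, then
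$|\Delta_i^1|\le c_*\bigl(\sum_j\theta^{j-i}e_j\bigr)|\Delta_i^2|$.
\item The Jacobian along a confined orbit is within a factor $2$ of
$a_{i,n}b_{i,n}$.
\item Let $(q_j)$ be an orbit with $Q(q_j,2r/b_{j,n})\subset B_j$ for all $j$.
Then every orbit that ends in $Q(q_n,r)$ stays in these smaller squares.
\end{enumerate}
\end{lemma}

\begin{proof}
The squares are convex, so $\Delta_{j+1}=(DG_j(0)+R_j)\Delta_j$ with
$\|R_j\|\le e_j$. The numbers $a_j$ and $b_j$ are bounded away from $0$ and
$\infty$, and $a_j\ge e^{\kappa/2}b_j$. For small $e_*$, non-zero vectors of
the horizontal cone are thus mapped into its interior, with norm multiplied by
a factor within $e_j$ of $a_j$. This gives (1), and also the backward
invariance of the vertical cone. In that cone the factor is within $e_j$ of
$b_j$, and the slopes $s_j=|\Delta_j^1|/|\Delta_j^2|$ satisfy
$a_js_j\le(b_j+e_j)s_{j+1}+e_j$. This gives (2). Item (3) holds because
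$\sum e_j$ is small. For (4), note that
$|G_j(p)-G_j(q_j)|\ge(b_j-e_j)|p-q_j|$ on $B_j$. As $G_j$ is a homeomorphism
of the plane, the image of $Q(q_j,\rho)\subset B_j$ contains
$Q(q_{j+1},(b_j-e_j)\rho)$.
\end{proof}

The next lemma compares the measure of a Pinsker set in two nearby regions of
arbitrarily small thickness. Given $x\in M'$ and a linear isomorphism $C$ with
$C(0,1)\in E^c(x)$, use the coordinates $(t,s)\mapsto\tx+C(t,s)$. Call a
function $g:[-\delta,\delta]\to[-\omega\delta,\omega\delta]$
\emph{$\omega$-flat} if it is $\omega$-Lipschitz. Its \emph{graph} is the
nearly vertical curve $t=g(s)$, and we put
\[
S(g,\tau)=\{(t,s):|s|\le\delta,\ |t-g(s)|\le\tau\}.
\]

\begin{lemma}\label{lem:sliver}
Given $\eta>0$ and $l\ge1$, there are $\omega>0$ and a set
$\cG=\cG(\eta,l)\subset M'$ with $m(M'\setminus\cG)<\eta$ such that the
following holds. Let $x\in\cG$, $\|C^{\pm1}\|\le l$, $0<\delta\le\omega$ and
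$0<\tau\le\omega\delta$. Let $g$ and $g'$ be $\omega$-flat on
$[-\delta,\delta]$.
\begin{enumerate}
\item Every Pinsker set $X$ satisfies
\[
\bigl|m(\tX\cap S(g,\tau))-m(\tX\cap S(g',\tau))\bigr|\le\eta\,m(S(g,\tau)).
\]
\item There is a set of orbits $\hy$, of measure at least $\omega\delta^2$,
such that $y_0$ lifts to the square $|t|,|s|\le\delta$ and $W^u(\hy)$, taken
through this lift, meets the graph of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta'=\min(\eta,1)/100$. Choose a compact set $P\subset M'$ on which
$E^c$ is continuous, and an angle $\beta>0$. For $\zeta,r_0>0$, let
$\hat\cG$ be the set of $\hy\in\pi^{-1}P$ with the following properties:
\begin{itemize}
\item $E^u(\hy)$ and $E^c(y_0)$ make an angle of at least $\beta$;
\item the arc of the leaf of radius $r_0$ about $\hy$ lies in $\xi(\hy)$;
\item along this arc, the tangent direction varies by at most $\zeta$, and the
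conditional density varies by a factor of at most $1+\zeta$.
\end{itemize}
By Lusin's theorem and Theorem \ref{thm:pesin}, we may fix $P$ and $\beta$ so
that, for every $\zeta$, a small enough $r_0$ gives
$\hm(\pi^{-1}M'\setminus\hat\cG)<\eta'^2$.

There is $N=N(\beta,l)\ge1$ such that $|ds/dt|\le N$ for any direction making
an angle of at least $\beta/2$ with $E^c(x)$. Fix $\zeta<\beta/4$ so small
that, on an arc as above with such directions, the conditional density with
respect to $t$ varies by a factor of at most $1+\eta'$. Then fix $r_0$.

Let $\phi$ be the density of $\pi_*(\hm|_{\hat\cG})$ with respect to $m$. We
have $\phi\ge1-\eta'$ on $M'$ outside a set of measure at most $\eta'$. By
Egorov's theorem, there is a set $\cG\subset P\cap\{\phi\ge1-\eta'\}$ with
$m(M'\setminus\cG)<\eta$ on which the convergence in Lebesgue's
differentiation theorem for $\phi$ is uniform.

Now let $x\in\cG$, and put $w=\eta'\delta/N$. Define
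\[
R=\{|t|\le w,\ |s|\le(1-2\eta')\delta\},\qquad
\Gamma=\hat\cG\cap\pi^{-1}R,
\]
identifying $R$ with its projection to $\T^2$. The eccentricity of $R$ is
bounded in terms of $\eta'$, $N$ and $l$. For small $\omega$ we therefore have
\[
(1-2\eta')\,m(R)\le\hm(\Gamma)\le m(R).
\]
We also require $2\omega N\le\eta'$, and that $E^c$ vary by less than
$\beta/4$ on $P\cap R$.

If $\omega$ is small, each $\hy\in\Gamma$ lies on an arc $I\subset\xi(\hy)$ of
its leaf that projects to the graph of an $N$-Lipschitz function
$s=\varphi(t)$, $|t|\le w$. This graph stays in $|s|\le\delta$. Two such arcs
in the same leaf are equal or disjoint. The function $t-g(\varphi(t))$ is
$(1+\eta')$-Lipschitz, and its range contains $[-\tau,\tau]$. In particular
the arc meets the graph of $g$, which proves (2) after decreasing $\omega$.

Write $S=S(g,\tau)$. The set of $t$ with $(t,\varphi(t))\in S$ has length at
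least $2\tau/(1+\eta')$. So the part of $I$ over $S$ carries a fraction of at
least $(1+\eta')^{-2}\tau/w$ of the conditional measure of $I$. By Lemma
\ref{lem:pinsker}, $\pi^{-1}X$ is a union of atoms. Summing over the arcs in
each atom and integrating, we obtain
\[
m(\tX\cap S)\ge(1+\eta')^{-2}\,\frac\tau w\,\hm(\Gamma\cap\pi^{-1}X).
\]
The same inequality holds for the complement of $X$. Moreover,
\[
(1-2\eta')^2m(S)\le\frac\tau w\,\hm(\Gamma)\le m(S).
\]
Together these inequalities show that $m(\tX\cap S)$ differs from
$\frac\tau w\hm(\Gamma\cap\pi^{-1}X)$ by at most $6\eta'm(S)$. The latter
quantity does not depend on $g$, and neither does $m(S)$. This proves (1).
\end{proof}

\begin{prop}\label{prop:density}
Let $X$ be a Pinsker set. For almost every $\hx\in\pi^{-1}X$, the entire
manifold $W^u(\hx)$ is contained in $X^*$.
\end{prop}

\begin{proof}
Suppose first that $\lam_2>0$. By Theorem \ref{thm:pesin} and Lemma
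\ref{lem:pinsker}, the open set $U(\hx)$ almost surely projects into $X$, up
to a Lebesgue null set. It therefore lifts into $X^*$. The same holds for
every $X_{-j}$, and exhaustion gives the result.

Now work over $M'$, with $\ep=\kappa/200$. For $\eta>0$, choose $l$ so that
$\|C(\hx)^{\pm1}\|\le l$ outside a set of measure $\eta$. Let
$\mathcal R_\eta$ be the set of $\hx$ that satisfy this bound and have
$x_0\in\cG(\eta,l)$. By the ergodic theorem, the set of $\hx\in\pi^{-1}M'$
whose backward orbit visits $\mathcal R_\eta$ with frequency zero has measure
at most $2\eta$. So almost every $\hx$ has positive frequency for arbitrarily
small $\eta$. Fix such an $\hx$ with $\tx_0\in X^*$, and such an $\eta$. The
ratio of consecutive visit times tends to one.

Let $p_0$ represent a point of $W^u(\hx)$ in the chart at time $0$, and let
$p_j$, $j\le0$, be its backward orbit. Then
$|p_{-j}|=O(e^{-(\lam_1-2\ep)j})$. Since $F(X_n^*)=X_{n+1}^*$, we may replace
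$\hx$, $p_0$ and $X$ by backward iterates and assume that
$\sum_{j<0}L_j|p_j|\le e_*/2$.

For each small $r>0$, there is $n$ with $\sigma^{-n}\hx\in\mathcal R_\eta$ and
\[
(\lam_1/4-\lam_2+\ep)\,n\le\log(1/r)\le(\lam_1/2-\lam_2-\ep)\,n .
\]
Write $a=a_{-n,0}$, $b=b_{-n,0}$ and $G=G_{-1}\circ\dots\circ G_{-n}$. Then
$n\to\infty$ as $r\to0$, and
\[
e^{-\lam_1n/2}\le r/b\le e^{-\lam_1n/4}.
\]
For $-n\le j<0$, put $B_j=Q(0,|p_j|+24r/b_{j,0})$. Since
$b/b_{j,0}\le e^{\ep n}$, we have
\[
e_j=L_j|p_j|+O\bigl(e^{(4\ep-\lam_1/4)n}\bigr).
\]
So Lemma \ref{lem:cones} applies for small $r$, and
$\sum_j\theta^{j+n}e_j\to0$ as $r\to0$.

Put $\delta=4r/b$ and $\tau=2r/a$. Then $\delta\to0$, and both $\tau$ and
$|p_{-n}|$ are $o(\delta)$. Pull back by $G$ the two vertical segments of
half-length $10r$ centered at $p_0$ and at $0$. By items (4) and (2) of Lemma
\ref{lem:cones}, the preimages contain the graphs of functions $g$ and $g'$ on
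$[-\delta,\delta]$. For small $r$ these functions are $\omega$-flat. Let
$S=S(g,\tau)$ and $S'=S(g',\tau)$. Each has area $32r^2/(ab)$. We claim that
\[
G^{-1}Q(p_0,r)\subset S\qquad\text{and}\qquad G(S')\subset Q(0,14r),
\]
and that the orbits of $G^{-1}Q(p_0,r)$ and of $S'$ are confined.

Indeed, by item (4), a point of $G^{-1}Q(p_0,r)$ has a confined orbit and lies
within $2r/b$ of $p_{-n}$. Compare it with the point of the graph of $g$ at
the same height. Their images under $G$ have first coordinates within $r$ of
each other, so by item (1) the two points are within $\tau$ of each other.
Next, compare a point of $S'$ with the point of the graph of $g'$ at the same
height. At time $j$ the latter lies in $Q(0,20r/b_{j,0})$. By item (1) and
induction, their distance at time $j$ is at most
$4r/a_{j,0}\le4r/b_{j,0}$. This proves the claim.

Let $N_j$ be the complement of $\tX_j$ in the chart at time $j$. Using the
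Jacobian estimate twice and Lemma \ref{lem:sliver} once, we get
\begin{align*}
\area(N_0\cap Q(p_0,r))&\le2ab\,\area(N_{-n}\cap S)\\
&\le2ab\,\area(N_{-n}\cap S')+64\eta r^2\\
&\le4\area(N_0\cap Q(0,14r))+64\eta r^2 .
\end{align*}
The first term on the last line is $o(r^2)$, because $\tx_0\in X^*$. As $\eta$
can be arbitrarily small, $p_0$ represents a density point of $\tX$.
\end{proof}

\section{Triviality of the Pinsker algebra}\label{sec:pinsker}

We first show that the maps $H_V$ do not collapse unstable manifolds. We then
treat the expanding and the saddle cases separately.

\begin{prop}\label{prop:nonconstant}
If $V$ is admissible, then $H_V$ is non-constant on $W^u(\hx)$ for almost
every $\hx$.
\end{prop}

\begin{proof}
The set of $\hx$ for which $H_V$ is constant on $W^u(\hx)$ is invariant, so up
to a null set it has the form $\pi^{-1}\Omega$. Suppose that $m(\Omega)>0$. By
Proposition \ref{prop:thin}, $H_V$ is not constant on any open set. Hence we
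may assume $\Omega\subset M'$.

Take $\gamma$ from Proposition \ref{prop:thin}, and choose the charts with
$12\ep<\gamma\log\mu$. Choose $\hx$, $\eta$ and $l$ so that $x_0$ is a density
point of $\Omega$, $x_0\in\cG(\eta,l)$ and $\|C_0^{\pm1}\|\le l$. Take
$\tx_0\in[0,1]^2$.

For large $n$, put $\delta=e^{-6\ep n}$ and $r=2\delta b_{0,n}$. The squares
$B_j=Q(0,4\delta b_{0,j})$, $0\le j<n$, have $e_j=O(e^{-2\ep n})$. By Lemma
\ref{lem:cones}, the vertical segment of half-length $r$ centered at the
origin at time $n$ pulls back to a curve through the origin at time $0$. This
curve contains the graph of an $\omega$-flat function on $[-\delta,\delta]$.
The image of that graph under $F^n$ has Euclidean diameter $O(e^{-4\ep n})$.
Consequently
\[
|H_V-H_V(\tx_0)|\le c\,\mu^{-n}
\]
on the graph, with $c$ independent of $n$.

Apply Lemma \ref{lem:sliver}(2). The orbits it provides that lie outside
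$\pi^{-1}\Omega$ have measure $o(\delta^2)$, and $H_V$ is constant on the
unstable manifolds of the others. So, for all large $n$,
\[
m\{y\in[-1,2]^2:|H_V(y)-H_V(\tx_0)|\le c\,\mu^{-n}\}
\ge\tfrac12\omega e^{-12\ep n}.
\]
Choose $n$ with $c\mu^{-n}\le r_i<c\mu^{1-n}$. For large $i$, this contradicts
Proposition \ref{prop:thin}.
\end{proof}

\begin{prop}\label{prop:expanding}
If $A$ is expanding, then $\Pi$ is trivial.
\end{prop}

\begin{proof}
Let $V(\hx)$ be the span of the differences $h(z)-h(z')$ with
$z,z'\in W^u(\hx)$. Then $V(\sigma\hx)=AV(\hx)$. Since there is an admissible
subspace, Proposition \ref{prop:nonconstant} gives $V(\hx)\ne0$ almost surely.
Suppose $V(\hx)$ equals a fixed line $V$ on a set of positive measure. By
recurrence, $V$ is invariant under a power of $A$, and hence under $A$. This
contradicts Proposition \ref{prop:nonconstant}. Thus, for each functional
$\ell\ne0$, the function $\ell\circ h$ is non-constant on almost every
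unstable manifold.

Suppose $X$ and $Y$ are disjoint Pinsker sets of positive measure. Let $\cA$
and $\cB$ consist of the images under $h$ of all paths in $X^*$ and in $Y^*$,
respectively. By Proposition \ref{prop:density}, these families satisfy the
hypothesis of Proposition \ref{prop:paths}. So there are a path $\alpha$ in
$X^*$, a path $\beta$ in $Y^*$ and a vector $v$ such that $h\circ\alpha$ and
$h\circ\beta+v$ cross stably.

Choose $k_n\in\Z^2$ with $A^{-n}k_n\to v$. Then, uniformly,
\[
A^{-n}F^n\alpha\to h\circ\alpha\qquad\text{and}\qquad
A^{-n}(F^n\beta+k_n)\to h\circ\beta+v .
\]
Hence $F^n\alpha$ meets $F^n\beta+k_n$ for large $n$. These paths lie in the
disjoint sets $X_n^*$ and $Y_n^*$, which is a contradiction.
\end{proof}

The remaining case completes the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:saddle}
If $A$ is a saddle, then $\Pi$ is trivial.
\end{prop}

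\begin{proof}
Suppose $X$ and $Y$ are disjoint Pinsker sets of positive measure. After
intersecting them with invariant sets, we may assume that on each of them
$\lam_2$ is positive, or is zero, or is bounded above by a negative constant.

\begin{claim}\label{claim:horizontal}
Almost every $W^u(\hx)$ is horizontal.
\end{claim}

\begin{proof}[Proof of the claim]
Two points $z,z'$ of $W^u(\hx)$ can be written as $F^jz_j+k_j$ and
$F^jz_j'+k_j$, with $k_j\in\Z^2$ and $|z_j-z_j'|\to0$. Therefore
\[
|\ell_s(z-z')|\le\mu_s^j|H^s(z_j)-H^s(z_j')|+2K\longrightarrow2K .
\]
Next, let $T(\hx)=\sup_{W^u(\hx)}H^u-H^u(\tx_0)$. We have
$T\circ\sigma=\mu_uT$, so by recurrence $T\in\{0,\infty\}$ almost surely. The
invariant set $\{T=0\}$ is a union of atoms of $\xi$, up to a null set. For
almost every $\hx$ in it, almost every point of $U(\hx)$ thus maximizes $H^u$
on the leaf. So $H^u$ is constant on $U(\hx)$, and by exhaustion it is
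constant on $W^u(\hx)$. Proposition \ref{prop:nonconstant} now shows that
$T=\infty$ almost surely. The same argument applies to $-H^u$.
\end{proof}

\begin{claim}\label{claim:Z}
For each $n$, the function $H^s$ is constant along every path in $X_n^*$, and
almost every point of $\tX_n$ belongs to $Z$. The same holds for $Y$.
\end{claim}

\begin{proof}[Proof of the claim]
By Claim \ref{claim:horizontal} and Proposition \ref{prop:density}, each
$Y_{n-j}^*$ contains a horizontal set and all its integer translates. If $H^s$
were non-constant along a path $\alpha$ in $X_n^*$, then by Lemma
\ref{lem:meet} some $F^{-j}\alpha\subset X_{n-j}^*$ would meet $Y_{n-j}^*$.
This is impossible. Almost every point of $\tX_n$ lies on a horizontal set
contained in $X_n^*$, and Proposition \ref{prop:equivariant} applies to that
set. Since this is true for all $n$, almost every point of $\tX_n$ lies
in $Z$.
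\end{proof}

\begin{claim}\label{claim:negative}
We have $\lam_2<0$ on $X$ and on $Y$.
\end{claim}

\begin{proof}[Proof of the claim]
By symmetry, it is enough to consider $X$. If $\lam_2>0$, then $X^*$ contains
an open disc. By Claim \ref{claim:Z}, $H^s$ is constant on this disc and
almost all of it lies in $Z$. We may translate it to meet $(0,1)^2$, which
contradicts Proposition \ref{prop:thin}.

Suppose $\lam_2=0$, and choose the charts with $12\ep<\gamma\log(1/\mu_s)$.
Take a typical $\hx\in\pi^{-1}X$ with $\tx_0\in X^*\cap[0,1]^2$. For large
$n$, let $B\subset\R^2$ be the image of $Q(0,e^{-6\ep n})$ under the chart at
time $0$. Apply Lemma \ref{lem:cones}(4) between times $-n$ and $0$, with
$B_j=Q(0,2e^{-5\ep n})$. It shows that $F^{-n}(B+k)$ has diameter at most one
for some $k\in\Z^2$. So $H^s$ oscillates by $O(\mu_s^n)$ on $B+k$, and
therefore also on $B\cap Z$. As $\tx_0$ is a density point of $Z$, the measure
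of $B\cap Z$ is at least a constant times $e^{-12\ep n}$. This again
contradicts Proposition \ref{prop:thin}.
\end{proof}

Choose the charts with $\lam_2<-10\ep$ on the invariant set
$\Omega=\bigcup_nX_n$. For $x\in\Omega$, take the lift $\tx\in[0,1)^2$ and
lift the stable arc through it.

\begin{claim}\label{claim:stable}
For almost every $x\in\Omega$, the function $H^s$ is non-constant on every
neighborhood of $\tx$ in its stable arc.
\end{claim}

\begin{proof}[Proof of the claim]
We may assume that $x$ is a density point of some $X_n$ and lies in some
$\cG(\eta,l)$. For small $\delta$, the stable arc near $\tx$ is the graph of
an $\omega$-flat function on $[-\delta,\delta]$. By Lemma \ref{lem:sliver}(2)
and Proposition \ref{prop:density}, a positive measure set of points of
$\tX_n\cap[-1,2]^2$ is joined to this graph by paths in $X_n^*$. If $H^s$ were
constant on the graph, Claim \ref{claim:Z} would give a level set of $H^s$
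that has positive measure in $[-1,2]^2\cap Z$. Proposition \ref{prop:thin}
excludes this.
\end{proof}

For a set $W\subset\T^2$, let $N_\tau(W)$ be its $\tau$-neighborhood.

\begin{claim}\label{claim:flux}
Let $W\subset\T^2$ be the projection of an arc in $\R^2$ on which $H^s$ is
non-constant. There is $c>0$ such that $m(Y_i\cap N_\tau(W))\ge c\tau$ for all
$i\in\Z$ and $0<\tau\le1$.
\end{claim}

\begin{proof}[Proof of the claim]
By Lemma \ref{lem:meet} and Claim \ref{claim:horizontal}, there is $j_0$ such
that the projection of almost every leaf meets $f^{-j_0}W$. Applying
$\sigma^{j_0}$, the projection of almost every leaf meets $W$. By exhaustion,
there is $j$ such that $f^j\pi U(\hy)$ meets $W$ for all $\hy$ over
$\{\lam_2<0\}$ outside a set of measure $m(Y)/4$.

For such a $\hy$, the set $U(\hy)$ is a curve on which the conditional density
is positive and continuous. Since $f^j$ is Lipschitz, the conditional measure
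of $\pi^{-1}f^{-j}N_\tau(W)$ is at least $c(\hy)\tau$ for all $\tau\le1$,
where $c(\hy)>0$. Discarding a further set of measure at most $m(Y)/4$, we may
assume $c(\hy)\ge c_0>0$. The set $\pi^{-1}Y_{i-j}$ is a union of atoms, lies
over $\{\lam_2<0\}$, and has measure $m(Y)$. Hence
\[
m(Y_i\cap N_\tau(W))=m(Y_{i-j}\cap f^{-j}N_\tau(W))
\ge\tfrac12c_0\,m(Y)\,\tau.\qedhere
\]
\end{proof}

Take a typical $\hx\in\pi^{-1}\Omega$. For $j\ge0$, put
$B_j=Q(0,\rho e^{-4\ep j})$, with $\rho\le1$ so small that $\sum e_j\le e_*$.
Choose $\delta\le\rho/4$ so small that the stable arc contains the graph of a
$1$-Lipschitz function $g$ on $[-\delta,\delta]$ whose points have confined
orbits. This is possible by Theorem \ref{thm:pesin}(2), and we choose $\rho$
and $\delta$ to depend measurably on $\hx$. These orbits tend to $0$, so by
Lemma \ref{lem:cones}(1) they remain in the vertical cone. By item (2) of that
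lemma, they lie in $Q(0,2\delta b_{0,j})$ at time $j$.

For $n\ge1$, put $\tau=\delta b_{0,n}/a_{0,n}$ and $S=S(g,\tau)$. Compare a
point of $S$ with the point of the graph at the same height. By Lemma
\ref{lem:cones}(1) and induction, their distance at time $j\le n$ is at most
$2a_{0,j}\tau\le2\delta b_{0,j}$. So the orbits of $S$ are confined until time
$n$, and the image of $S$ at that time lies in
\[
Q_n=Q(0,4\delta b_{0,n}).
\]
The set $S$ contains a neighborhood, of size proportional to $\tau$, of the
part of the graph with $|s|\le\delta/2$. By Claims \ref{claim:stable} and
\ref{claim:flux}, each $\tilde Y_i$ meets $S$ in a set of chart area at least
$c\tau$, where $c>0$ is independent of $i$ and $n$. By Lemma
\ref{lem:cones}(3), each $\tilde Y_i$ then meets $Q_n$ in a set of chart area
at least
\[
\tfrac12a_{0,n}b_{0,n}\,c\tau=\frac{c}{128\,\delta}\,\area(Q_n).
\]

Let $\vartheta(\hx)$ be the infimum, over $i\in\Z$ and $n\ge1$, of the
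proportion of $Q_n$ occupied by $\tilde Y_i$. We have shown that $\vartheta>0$
almost everywhere on $\pi^{-1}\Omega$. By recurrence, for almost every
$\hx\in\pi^{-1}X$ there are $\vartheta_0>0$ and infinitely many $n$ with
$\vartheta(\sigma^{-n}\hx)\ge\vartheta_0$. For these $n$, the square $Q_n$
associated with $\sigma^{-n}\hx$ is centered at the origin in the chart of
$\hx$, and its radius is at most $e^{-9\ep n}$. A proportion at least
$\vartheta_0$ of it is occupied by $\tilde Y$. So almost no point of $X$ is a
density point of $X$. This contradiction proves the proposition.
\end{proof}

\begin{remark}
The proof does not show that the Lyapunov exponents of $f$ are non-zero, and
we make no claim about the Bernoulli property.
\end{remark}

\end{document}
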